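\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[margin=2.3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ul}{\mathrm{ul}}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fc}{\mathfrak c}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cI}{\mathcal I}
\newcommand{\bM}{\mathbf M}
\newcommand{\vt}{\vartheta}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\sgn}{sgn}
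\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Resolution and asymptotic stability for mKdV]{Soliton resolution and asymptotic stability of multi-solitons\\ for the modified Korteweg-de Vries equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every real solution of the focusing modified Korteweg-de Vries equation with data in $H^s(\R)$, $s>-\frac12$, approaches an exact pure multi-soliton solution as $t\to+\infty$. The convergence holds in the uniformly local $H^s$ norm on the whole line, and in $H^s(\beta t,\infty)$ for every $\beta>0$. We assume no weight, no smallness and no spectral condition, so the limit may contain infinitely many solitons and breathers. We also show that $N$-solitons are asymptotically stable in $H^s(\R)$ for all $s>-\frac12$, with constant limiting speeds and phases. The proof sorts the factors of the transmission coefficient by speed, using maximum principles in the spectral variable.
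\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study the large time behavior of real solutions of the focusing modified Korteweg-de Vries equation
\begin{equation}\label{mkdv}\tag{mKdV}
u_t+(u_{xx}+u^3)_x=0,\qquad (t,x)\in\R\times\R .
\end{equation}
This equation is integrable by inverse scattering~\cite{Wa}. Harrop-Griffiths, Killip and Visan~\cite{HKV} have shown that it is globally well posed in $H^s(\R)$ for every $s>-\frac12$.

Its simplest nondecaying solutions are the solitons $Q_c(x-ct-x_0)$, where $c>0$ and $Q_c(x)=\sqrt{2c}\sech(\sqrt c\,x)$. Given speeds $\mathbf c=(c_1,\dots,c_N)$ with $0<c_1<\dots<c_N$ and phases $\mathbf x\in\R^N$, we write $U_{\mathbf c}(t;\mathbf x)$ for the $N$-soliton, normalized as in~\cite[Section 2]{LW}. It splits as $t\to\pm\infty$ into $N$ solitons of speeds $c_j$. There are also breathers, which may travel in either direction, and multi-poles. The \emph{soliton resolution conjecture} predicts that every solution eventually consists of such objects and of a part which disperses.

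Using the variational method of Maddocks and Sachs~\cite{MS}, Le Coz and Wang~\cite{LW} proved that $N$-solitons are orbitally stable in $H^N$. Koch and Tataru~\cite{KT24} obtained orbital stability in $H^s$ for all $s>-\frac12$. These results leave open whether the perturbed solution converges. Our first theorem shows that it does.

\begin{theorem}\label{thm:stab}
Let $s>-\frac12$, $N\geq1$, $0<\beta<c_1<\dots<c_N$ and $\mathbf x\in\R^N$. For every $\eps>0$ there is $\delta>0$ with the following property. If $u$ solves \eqref{mkdv} and $\norm{u(0)-U_{\mathbf c}(0;\mathbf x)}_{H^s}<\delta$, then there are constant speeds $\mathbf c'$ and phases $\mathbf x^\pm$, with $|\mathbf c'-\mathbf c|+|\mathbf x^\pm-\mathbf x|<\eps$, such that
\begin{gather}
\sup_{t\in\R}\norm{u(t)-U_{\mathbf c'}(t;\mathbf x^\pm)}_{H^s(\R)}<\eps,\label{orb}\\
\lim_{t\to\pm\infty}\norm{u(t)-U_{\mathbf c'}(t;\mathbf x^\pm)}_{H^s(\{\pm x>\beta|t|\})}=0.\label{asy}
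\end{gather}
\end{theorem}

The new statement is \eqref{asy}; a bound of the type \eqref{orb}, with linear dependence on $\delta$, is in~\cite{KT24}. The convergence is an instance of a description of \emph{all} solutions. To state it, we attach to $u$ the reciprocal $a$ of its transmission coefficient (Section~\ref{sec:prelim}). This is a holomorphic function on the upper half-plane $\C_+$, bounded by $1$ and independent of time. It is determined by its zeros, called the \emph{eigenvalues}, and by a positive measure $\nu$ on $\R$, the boundary value of $-\frac1\pi\log|a|$. We call $u$ a \emph{pure multi-soliton} if $\nu=0$, that is, if $a$ is a Blaschke product (empty, finite or infinite). Such functions are explicit when the product is finite, and are $H^s$ limits of the explicit ones otherwise (Proposition~\ref{prop:multi}). The \emph{speed} of $z=\xi+i\eta\in\overline{\C_+}$ is
\[
\fc(z)=4\eta^2-12\xi^2 .
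\]
Finally, let $\norm f_{H^s_\ul}=\sup_{y\in\R}\norm f_{H^s(y,y+1)}$. Our main result is as follows.

\begin{theorem}\label{thm:res}
Let $s>-\frac12$ and let $u$ be the solution of \eqref{mkdv} with arbitrary real data in $H^s(\R)$. There is a pure multi-soliton solution $U^+\in C(\R,H^s)$, with the same eigenvalues and multiplicities as $u$, for which the following holds.
\begin{enumerate}
\item[(i)] For every $\beta>0$,
\[
\lim_{t\to+\infty}\Big(\norm{u(t)-U^+(t)}_{H^s_\ul}+\norm{u(t)-U^+(t)}_{H^s(\beta t,\infty)}\Big)=0 .
\]
\item[(ii)] Let $\mathcal C$ be the set of speeds of the eigenvalues. For each $c\in\mathcal C$ there is a pure multi-soliton solution $U^+_c$, whose eigenvalues are those of speed $c$, such that
\[
\limsup_{t\to+\infty}\norm[\Big]{u(t)-\sum_{c\in\mathcal C'}U_c^+(t)}_{H^s_\ul}\longrightarrow0
\]
as the finite set $\mathcal C'$ increases to $\mathcal C$.
\item[(iii)] If $s\geq0$, then for every $c\in\R$ which is not the speed of an atom of $\nu$,
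\[
\lim_{t\to+\infty}\int_{-\infty}^{ct}|u-U^+|^2\,dx=4\,\nu\big(\{\xi\in\R:\fc(\xi)<c\}\big).
\]
\end{enumerate}
\end{theorem}

The same holds as $t\to-\infty$, since $u(-t,-x)$ is also a solution. Let us comment on the statement. The range of $s$ is the whole range in which the flow is known to exist. For $s>\frac12$, (i) gives $\norm{u(t)-U^+(t)}_{L^\infty(\R)}\to0$. If $c$ is the speed of a single simple eigenvalue $i\eta$, or of a single simple pair $\pm\xi+i\eta$, then $U_c^+$ is a soliton (up to sign) or a breather. Otherwise it is a multi-pole or a bound state of such waves. By (iii), the remainder spreads with the group velocities of the Airy equation, and convergence in $L^2(\R)$ fails unless $u$ is itself a pure multi-soliton. We obtain no rate of decay, and we do not describe the phase of the remainder.

The closest earlier result is due to G.~Chen and Liu~\cite{CL}. They prove soliton resolution and asymptotic stability for \eqref{mkdv} in weighted Sobolev spaces, for generic data: $a$ must have finitely many zeros, all simple and none real. In that class they obtain precise asymptotics for the radiation; see also~\cite{GPR} for localized perturbations of one soliton. Without weights, Martel, Merle and Tsai~\cite{MMT} proved asymptotic stability of sums of decoupled solitons in $H^1$, with time-dependent translation parameters. Martel and Merle~\cite{MM} showed that the shift of a soliton converges under an extra decay assumption, and recall that for KdV it may diverge for $H^1$ data. Theorem~\ref{thm:stab} shows that this does not happen for \eqref{mkdv}. For the stability of breathers we refer to~\cite{AM}.

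Related questions have recently been answered for other integrable models. For the Benjamin-Ono equation, Gassot, G\'erard and Miller~\cite{GGM} proved soliton resolution for weighted data, and Badreddine, Killip and Visan~\cite{BKV} described $L^2$ solutions on windows moving at constant speed. X.~Chen~\cite{Ch} treated all $L^2$ data for the defocusing cubic Schr\"odinger equation, and showed that modified scattering with a fixed profile can fail there. Eckhardt~\cite{Ec} resolved reflectionless integrable solutions of KdV into infinitely many solitons.

Our approach uses neither a linearized operator nor a reflection coefficient. We study weak limits of translates of $u(t)$, in the spirit of Remling's theorem on reflectionless limit points~\cite{Re} and of Kotani's extension of it to KdV~\cite{Ko}. Combining such limits with the transmission coefficient is an idea used by Killip and Visan~\cite{KV} for orbital stability.

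The proof is organized as follows. In Section~\ref{sec:prelim} we construct the Jost solutions, and show that their values at any two points of space-time are related by an \emph{entire} function of the spectral parameter. Section~\ref{sec:compact} contains the compactness tools. A weak limit $v$ of translates yields a factorization $a=\alpha_-a_v\alpha_+$, where $\alpha_\pm$ record what has escaped to $\pm\infty$. In Section~\ref{sec:multi} we construct pure multi-solitons with prescribed data.

The core of the paper is Section~\ref{sec:infinity}. Along a ray of speed $c$, the maximum principle shows that the part of $a$ slower than $c$ goes into $\alpha_-$, and the faster part into $\alpha_+$. This leaves the eigenvalues of speed $c$, and possibly atoms of $\nu$ of speed $c$. We prove that such an atom contributes nothing to $v$ and always splits in the same proportion. For this we use scaling limits of subharmonic functions, as in the work of Eremenko and Sodin on value distribution~\cite{ES}, and a theorem from~\cite{EFS}. Both main results are deduced in Section~\ref{sec:proofs}.

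\section{Preliminaries}\label{sec:prelim}

Throughout, $s>-\frac12$ is fixed and all potentials are real. We work with $q=u/\sqrt2$, which solves $q_t+q_{xxx}+6q^2q_x=0$. By \cite[Theorem 1.1]{HKV}, the flow extends uniquely from the Schwartz space to a continuous map $\R\times H^s\to H^s$. The word \emph{solution} refers to this flow. Convergence of holomorphic functions is always locally uniform.

\subsection{Bounded holomorphic functions}
We recall some classical facts (see \cite[Chapter II]{Ga}). Let $f\not\equiv0$ be holomorphic on $\C_+$, with $|f|\leq1$ and zeros $z_j$. Then, for $z=\xi+i\eta$,
\begin{equation}\label{rep}
-\log|f(z)|=\sum_j\log\Big|\frac{z-\bar z_j}{z-z_j}\Big|+\int_\R\frac{\eta\,d\nu_f(\tau)}{|z-\tau|^2}+\nu_\infty\eta ,
\end{equation}
where $\nu_\infty\geq0$ and the \emph{boundary measure} $\nu_f$ is the vague limit of $-\frac1\pi\log|f(\xi+i\eta)|\,d\xi$ as $\eta\to0$. Every superharmonic $\phi\geq0$ on $\C_+$ satisfies
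\begin{equation}\label{poisson}
\frac1\pi\int_\R\frac{\kappa\,\phi(\xi+i\eta)}{(\xi-\xi_1)^2+\kappa^2}\,d\xi\leq\phi\big(\xi_1+i(\kappa+\eta)\big),\qquad\kappa,\eta>0 .
\end{equation}
This controls $\phi$ on strips near $\R$. Consequently, if $|f_n|\leq1$ and $f_n\to f\not\equiv0$, then
\begin{equation}\label{L1}
\log|f_n|\to\log|f|\quad\text{in $L^1$ of every bounded subset of $\C_+$.}
\end{equation}

We say that $f$ is \emph{symmetric} if $\overline{f(-\bar z)}=f(z)$. Let $\fS$ be the class of symmetric holomorphic $f$ with $|f|\leq1$ and $f(i\kappa)\to1$ as $\kappa\to+\infty$. An element of $\fS$ has $\nu_\infty=0$ and is determined by its zeros and its boundary measure. A symmetric subfamily of these zeros, together with an even measure below $\nu_f$, defines a \emph{divisor} of $f$ in $\fS$. We write $f\equiv g\bmod B$ if $f-g$ vanishes at each zero of $B$ to at least the order of $B$.

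\subsection{Jost solutions}
Let
\[
\sigma_1=\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\quad E=\begin{pmatrix}0&0\\0&1\end{pmatrix}.
\]
For $q\in H^s$ and $z\in\C_+$, we consider the Zakharov-Shabat system for a matrix $M=(m_-,m_+)$:
\begin{equation}\label{zs}
\partial_xM=-iz[\sigma_3,M]+qJM .
\end{equation}
To give it a meaning, set $\rho=(1+\partial_x)^{-1}q\in H^{s+1}\subset L^2\cap C_0$. The equation for $m_-$ says that $\mu=e^{-\rho J}m_-$ is a classical solution of
\begin{equation}\label{gauge}
\mu'=\big(2iz\,e^{-\rho J}Ee^{\rho J}+\rho J\big)\mu .
\end{equation}
The reflection $M(x)\mapsto\sigma_1M(-x)\sigma_1$ exchanges the columns and replaces $q$ by $q(-\cdot)$, so it suffices to discuss $m_-$. Every solution satisfies
\begin{equation}\label{mono}
\partial_x|m_-|^2=-4\eta\,|m_{-,2}|^2 .
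\end{equation}

\begin{lemma}\label{lem:jost}
System \eqref{zs} has a unique solution $M_q$ such that $m_-\to e_1$ as $x\to-\infty$ and $m_+\to e_2$ as $x\to+\infty$. It is holomorphic and symmetric in $z$, it depends continuously on $q\in H^s$, and $0<|m_\pm|\leq1$. Any solution of the equation for $m_\pm$ which has length at most $1$ on $\R$ equals $\alpha m_\pm$ with $|\alpha|\leq1$. Finally,
\begin{equation}\label{nomass}
\lim_{\eta\to0}\int_\R\frac{\log|m_\pm(0,\xi+i\eta)|}{1+\xi^2}\,d\xi=0 .
\end{equation}
\end{lemma}

\begin{proof}
The matrix in \eqref{gauge} is $2izE+V$, with $|V|\lesssim|\rho|$ and $|V_{11}|\lesssim\rho^2$. Here the constants are locally uniform in $z\in\C_+$. Let $\mu^y$ be the solution with $\mu^y(y)=e_1$. By \eqref{mono}, $|\mu^y|\leq1$ on $[y,\infty)$. Duhamel's formula and Young's inequality give $\norm{\mu_2^y}_{L^2\cap L^\infty(y,x)}\lesssim\norm\rho_{L^2(y,x)}$, and then $|\mu_1^y(x)-1|\lesssim\norm\rho_{L^2(y,x)}^2$. Using \eqref{mono} again, for $y'<y\leq x$ we get
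\[
|\mu^{y'}(x)-\mu^y(x)|\leq|\mu^{y'}(y)-e_1|\lesssim\norm\rho_{L^2(-\infty,y)} .
\]
Letting $y'\to-\infty$ produces $m_-$, with the stated bounds and dependence on $z$ and $q$. The determinant of two solutions is a multiple of $e^{2izx}$, which is unbounded at $-\infty$. So bounded solutions are proportional to $m_-$, and $|\alpha|\leq1$ follows by letting $x\to-\infty$.

By \eqref{mono}, $|m_-(0,z)|\geq e^{-2\eta R}|m_-(-R,z)|$ for $R>0$. Applying \eqref{poisson} to $-\log|m_-(-R,\cdot)|$, we find that the lower limit in \eqref{nomass} is at least $\pi\log|m_-(-R,i)|$. This tends to $0$ as $R\to\infty$.
\end{proof}

The function $a_q=\det M_q$ is independent of $x$. It satisfies $|a_q|\leq1$ and is invariant under translation and reflection of $q$.

On the imaginary axis, \eqref{zs} reduces to a scalar equation. For $h>0$ set
\[
\kappa=\frac1{2h},\qquad R_h=(1+h\partial_x)^{-1},\qquad F_q(h)=-\frac1h\log|a_q(i\kappa)| ,
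\]
and let $\mathcal A$ be the Wiener algebra of functions with integrable Fourier transform.

\begin{lemma}\label{lem:prufer}
If $\norm{hR_hq}_{\mathcal A}$ is below a small absolute constant, then $m_-(x,i\kappa)=|m_-|(\cos\vt,-\sin\vt)$, where $\vt=\vt_q$ is the small solution in $\mathcal A\cap L^2$ of
\begin{equation}\label{prufer}
\vt'+\kappa\sin2\vt=q,\qquad\text{that is,}\qquad\vt=R_h\big(hq+\vt-\tfrac12\sin2\vt\big).
\end{equation}
We have $\norm\vt_\infty\leq2\norm{hR_hq}_{\mathcal A}\leq1$ and $\norm{\vt-hR_hq}_2\lesssim\norm\vt_\infty^2\norm\vt_2$. Moreover,
\begin{equation}\label{mass}
-\log|m_-(x,i\kappa)|=\frac1h\int_{-\infty}^x\sin^2\vt,\qquad F_q(h)=\frac1{h^2}\int_\R\sin^2\vt\approx\norm{R_hq}_2^2 .
\end{equation}
\end{lemma}

\begin{proof}
The contraction principle gives $\vt$ and its bounds. The vector $m_-(x,i\kappa)$ is real. In polar coordinates, its equation becomes \eqref{prufer} together with $\partial_x\log|m_-|=-2\kappa\sin^2\vt$. If two solutions of \eqref{prufer} tend to $0$ at $-\infty$, the modulus of their difference is nonincreasing near $-\infty$, so they coincide. Finally, $a_q=\lim_{x\to+\infty}m_{-,1}$.
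\end{proof}

Fix $s_0\in(-\frac12,0)$, with $s_0=s$ if $s<0$. For $h\leq1$, the Cauchy-Schwarz inequality bounds $\norm{hR_hq}_{\mathcal A}^2+h\norm{R_hq}_2^2$ by $Ch^{1+2s_0}\norm q_{H^{s_0}}^2$. Hence the lemma applies for small $h$, and
\begin{equation}\label{normal}
M_q(x,i\kappa)\to\Id\quad\text{as $\kappa\to+\infty$, uniformly in $x$ and on bounded subsets of $H^s$.}
\end{equation}
In particular $a_q\in\fS$, and $a_q=1$ only if $q=0$. By \eqref{rep}, a zero $z_0$ with $\fc(z_0)\geq0$ forces $|a_q(i|z_0|)|\leq\frac12$. So, for $\beta>0$ and $q$ in a bounded set, the zeros of speed at least $\beta$ lie in a fixed compact subset of $\C_+$.

\subsection{Time evolution}
Let $q$ be a solution and write $M(t,x,z)=M_{q(t)}(x,z)$. We mark values at $(t,x)=(0,0)$ by a superscript $0$. Set
\[
\theta=zx+4z^3t,\qquad\text{so that}\qquad\im\theta=\eta\,\big(x-\fc(z)t\big).
\]

\begin{proposition}\label{prop:entire}
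The function $a=a_{q(t)}$ is independent of $t$. For each $(t,x)$ there is an entire matrix function $\cT(z)$, with determinant $1$ and unitary on $\R$, such that $Me^{-i\theta\sigma_3}=\cT M^0$ on $\C_+$. Equivalently, for $p\in\C^2$,
\begin{equation}\label{key}
a\,\cT p=e^{-i\theta}\det(p,m_+^0)\,m_-+e^{i\theta}\det(m_-^0,p)\,m_+ .
\end{equation}
\end{proposition}

\begin{proof}
For Schwartz solutions, it is classical~\cite{Wa} that $\Psi=Me^{-i\theta\sigma_3}$ solves the Lax pair
\[
\Psi_x=(-iz\sigma_3+qJ)\Psi,\qquad\Psi_t=\big(-4iz^3\sigma_3+4z^2qJ+2iz(q^2\sigma_3+q_x\sigma_1)-(q_{xx}+2q^3)J\big)\Psi .
\]
The coefficients are polynomial in $z$, traceless, and skew-Hermitian for real $z$. So $\det\Psi=a$ is constant, and the propagator $\cT$ from $(0,0)$ to $(t,x)$ has the required properties. It also satisfies $\norm{\cT(\bar z)}=\norm{\cT(z)}$. Formula \eqref{key} is Cramer's rule.

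In general, approximate $q$ by Schwartz solutions $q_n$. By \eqref{key}, $\log\norm{\cT_n}\leq|\im\theta|+\log(2/|a_n|)$ on $\C_+$. By \eqref{L1} and reflection, the subharmonic functions $\log^+\norm{\cT_n}$ are bounded in $L^1_{\mathrm{loc}}(\C)$. They are therefore locally uniformly bounded on $\C$, and Montel's theorem and Lemma~\ref{lem:jost} allow us to pass to the limit.
\end{proof}

Let $B$ be the Blaschke product formed with the zeros of $a$. Since $m_\pm^0\neq0$, there is a symmetric nonvanishing holomorphic function $\gamma$ near these zeros, unique modulo $B$, such that $m_-^0\equiv\gamma m_+^0\bmod B$. We call it the \emph{norming function}; at a simple zero it reduces to a constant. By Proposition~\ref{prop:entire},
\begin{equation}\label{norming}
m_-(t,x,\cdot)\equiv\gamma\,e^{2i\theta}\,m_+(t,x,\cdot)\mod B .
\end{equation}

\section{Compactness Properties}\label{sec:compact}

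\subsection{A priori bounds}
A bounded subset of $H^s$ is \emph{equicontinuous} if $\int_{|\xi|>R}\jb\xi^{2s}|\hat q|^2\to0$ uniformly on it as $R\to\infty$. On such a set, convergence in $H^{-1}$ implies convergence in $H^s$. Bounds for orbits in terms of $a$ go back to \cite{KT18,KVZ}, and equicontinuity of orbits for $|s|<\frac12$ is in~\cite{HKV}. We need a version for all $s$ which also covers divisors of $a$.

\begin{proposition}\label{prop:K}
Let $\mathcal Q\subset H^s$ be compact. Then the set
\[
\cK=\{q\in H^s:\ |a_q|\geq|a_{q_0}|\text{ on }\C_+\text{ for some }q_0\in\mathcal Q\}
\]
is bounded and equicontinuous in $H^s$.
\end{proposition}

\begin{proof}
Let $q$ and $q_0$ be as in the statement, so that $F_q\leq F_{q_0}$.

\emph{Step 1: $s<0$.} Set $\norm q_h^2=\int(h^{-2}+\xi^2)^s|\hat q|^2$ and $\phi_q(h)=h^{s+1/2}\norm q_h$. The function $\phi_q$ is continuous, nondecreasing, tends to $0$ at $0$, and controls $\norm{hR_hq}_{\mathcal A}$. So there is $\delta_1>0$ such that, by \eqref{mass},
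\[
\phi_q(h)\leq\delta_1\quad\Longrightarrow\quad\norm q_h^2\approx\int_0^hF_q(\tau)\,\tau^{-2s-1}\,d\tau .
\]
Choose $h_0$ such that $\phi_{q_0}(h_0)\ll\delta_1$ on $\mathcal Q$. For $h\leq h_0$, the inequality $\phi_q(h)\leq\delta_1$ then implies $\phi_q(h)\lesssim\phi_{q_0}(h)\ll\delta_1$. By continuity, $\norm q_h\lesssim\norm{q_0}_h$ for all $h\leq h_0$. The right side tends to $0$ with $h$, uniformly on $\mathcal Q$, which proves the claim.

\emph{Step 2: an expansion for $s\geq0$.} Since $F_q(h)\to\norm q_2^2$ as $h\to0$, we have $\norm q_2\leq\norm{q_0}_2$. Iterating \eqref{prufer} gives, for small $h$,
\[
F_q(h)=\int\frac{|\hat q|^2}{1+h^2\xi^2}+\sum_{\ell\geq4\text{ even}}h^{\ell-2}\int_{\xi_1+\dots+\xi_\ell=0}\mathfrak m_\ell(h\xi_1,\dots,h\xi_\ell)\prod_j\hat q(\xi_j).
\]
Here $\mathfrak m_\ell$ is a linear combination of products of at most $2\ell$ factors $(1+i\sum_{j\in S}\xi_j)^{-1}$, and every singleton $S$ occurs in each product. Comparison with the majorant equation $y=x+\frac12\sinh2y-y$ shows that the moduli of the coefficients add up to at most $C^\ell$. Thus $|\mathfrak m_\ell|\leq C^\ell\prod\jb{\xi_j}^{-1}$ for real arguments, and $|\mathfrak m_\ell|\leq C^\ell$ for complex arguments with $\sum|\xi_j|\leq\frac12$. As $a_q$ is invariant under reflection of $q$, we may replace $\mathfrak m_\ell$ by its even part.

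Fix an integer $k\geq s+\frac12$. Define $\lambda_j$ and the operator $\Delta$ by
\[
w(y):=y^{2k}\prod_{j=1}^{k+1}\frac1{1+y^2/j^2}=\sum_{j=1}^{k+1}\frac{\lambda_j}{1+y^2/j^2},\qquad\Delta\varphi(h)=\sum_{j=1}^{k+1}\lambda_j\varphi(h/j).
\]
Then $\Delta$ annihilates $1,h^2,\dots,h^{2k-2}$. Let $h\leq h_1\leq1$ and $r=\max\big(h,(h_1^{-1}+2\sum|\xi_j|)^{-1}\big)$. We have
\[
\big|\Delta\big[h^{\ell-2}\mathfrak m_\ell(h\xi_1,\dots,h\xi_\ell)\big]\big|\leq C^\ell(h/r)^{2k}\,r^{\ell-2}\prod_j\jb{r\xi_j}^{-1}.
\]
This is immediate if $r=h$. If $r>h$, it follows from the Schwarz lemma on the disc of radius $r$. Suppose that $\xi_1,\xi_2$ are the two largest frequencies. Then $r^{-2s}\leq C^\ell h_1^{-2s}\jb{\xi_1}^s\jb{\xi_2}^s$, because $\sum\xi_j=0$. For $j\geq3$ we use $r\jb{r\xi_j}^{-1}\leq r^{1/3}\jb{\xi_j}^{-2/3}$. The right side above is therefore at most
\[
C^\ell h^{2s+2/3}\,h_1^{(\ell-4)/3-2s}\jb{\xi_1}^s\jb{\xi_2}^s\prod_{j\geq3}\jb{\xi_j}^{-2/3}.
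\]
Now $\norm{\jb\xi^{-2/3}\hat q}_1\lesssim\norm q_2$. Fixing $h_1$ small in terms of $\mathcal Q$, we apply Young's inequality and sum over $\ell$ to obtain
\begin{equation}\label{exp}
\Big|\Delta F_q(h)-\int w(h\xi)|\hat q|^2\Big|\lesssim h^{2s+2/3}\norm q_{H^s}^2 .
\end{equation}

\emph{Step 3: conclusion for $s\geq0$.} Apply \eqref{rep} to $f=a_{q_0}/a_q\in\fS$. Let $\mu$ be twice the sum of $\nu_f$ and of the length measures on the segments $[\bar z_j,z_j]$. By Fatou's lemma, $\mu$ has mass at most $\norm{q_0}_2^2$, so it is supported in a fixed horizontal strip. For small $h$, \eqref{rep} reads
\[
F_{q_0}(h)-F_q(h)=\int\frac{d\mu(\zeta)}{1+4h^2\zeta^2},\qquad\text{whence}\qquad\Delta(F_{q_0}-F_q)(h)=\int\re w(2h\zeta)\,d\mu(\zeta).
\]
The last integrand is nonnegative when $|\arg\zeta^2|\leq\pi/(4k+2)$. The rest of the strip is bounded, and there the integrand is $O(h^{2k})$. So $\Delta F_q\leq\Delta F_{q_0}+Ch^{2k}$. We use \eqref{exp} for $q$ and $q_0$, and integrate against $h^{-2s-1}dh$:
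\[
\int W(h\xi)|\xi|^{2s}|\hat q|^2\leq\int W(h\xi)|\xi|^{2s}|\hat q_0|^2+Ch^{2/3}\big(1+\norm q_{H^s}^2\big),\qquad W(y)=\int_0^{|y|}\frac{w(\tau)}{\tau^{2s+1}}\,d\tau .
\]
The function $W$ is bounded, increasing in $|y|$, and vanishes at $0$. Choosing one small $h$ and using the $L^2$ bound, we absorb the last term and bound $\norm q_{H^s}$. Letting $h\to0$ then gives equicontinuity.
\end{proof}

\subsection{Weak and strong convergence}
From now on $h$, and hence $\kappa$, is fixed so that Lemma~\ref{lem:prufer} applies on the bounded set under consideration.

\begin{lemma}\label{lem:weak}
If $q_n\rightharpoonup v$ in $H^s$, then along a subsequence there are $\alpha_\pm\in\fS$ such that
\begin{equation}\label{weak}
M_{q_n}(x,\cdot)\to M_v(x,\cdot)\diag(\alpha_-,\alpha_+)\qquad\text{for all }x .
\end{equation}
In particular $a_{q_n}\to\alpha_-a_v\alpha_+$, and $\vt_{q_n}\to\vt_v$ pointwise.
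\end{lemma}

\begin{proof}
By Montel's theorem we may assume that $M_{q_n}(0,\cdot)$ converges. The functions $\rho_n$ converge locally uniformly, by compact embedding. So, by \eqref{gauge}, $M_{q_n}$ converges to a solution of \eqref{zs} for $v$ with columns of length at most $1$. We conclude with Lemma~\ref{lem:jost} and \eqref{normal}.
\end{proof}

Let $\cK$ be as in Proposition~\ref{prop:K}, let $q_n\in\cK$, and let $I_n=(y_n,\infty)$ with $y_n\geq-\infty$. We say that $(q_n)$ \emph{carries no radiation on $I_n$} if two conditions hold. First, $a_{q_n}$ converges. Second, $\alpha_+$ is a Blaschke product whenever a subsequence of $q_n(\cdot+x_n)$, with $x_n\in I_n$, converges weakly to $v=0$ and satisfies \eqref{weak}.

\begin{lemma}\label{lem:strong}
Let $q_n,\tilde q_n\in\cK$ be such that $(q_n-\tilde q_n)(\cdot+x_n)\rightharpoonup0$ for every choice of $x_n\in I_n$. Set $\vt_n=\vt_{q_n}$ and $d_n=\vt_{q_n}-\vt_{\tilde q_n}$.
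\begin{enumerate}
\item We have $\sup_{x\in I_n}\big(\norm{q_n-\tilde q_n}_{H^s(x,x+1)}+|d_n(x)|\big)\to0$.
\item If $(q_n)$ carries no radiation on $I_n$, then $\int_{I_n}|\vt_nd_n|\to0$.
\item If neither sequence carries radiation on $I_n$, then $\norm{q_n-\tilde q_n}_{H^s(y_n+1,\infty)}\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By equicontinuity, weak convergence in $\cK$ implies convergence in $H^s_{\mathrm{loc}}$. The claim on $d_n$ follows from Lemma~\ref{lem:weak}.

(2) Let $\delta_n=\frac1n+\sup_{I_n}|d_n|$ and $E_n=\{x\in I_n:(e^{-|\cdot|}*\vt_n^2)(x)<\delta_n^{1/2}\}$. The set $I_n\setminus E_n$ has measure $O(\delta_n^{-1/2})$, so it contributes $O(\delta_n^{1/2})$. Since $d_n$ is bounded in $L^2$, it remains to show that $\int_{E_n}\sin^2\vt_n\to0$. By \eqref{mass}, this integral is $h$ times the measure of $\Lambda_n(E_n)$, where $\Lambda_n=-\log|m_{-,q_n}(\cdot,i\kappa)|$ is $C^1$ and monotone.

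Holomorphic maps from $\C_+$ to the closed unit ball of $\C^2$ form a compact metrizable space. Passing to a subsequence, we may assume that the closures of $\{m_{-,q_n}(x,\cdot):x\in E_n\}$ converge, in the Hausdorff metric, to a compact set $\Gamma$. For $x_n\in E_n$, any weak limit $v$ of $q_n(\cdot+x_n)$ has $\vt_v=0$, so $v=0$. Hence each element of $\Gamma$ is $(a/b)e_1$, where $a=\lim a_{q_n}$ and $b$ is a Blaschke divisor of $a$. By \eqref{mono}, these $b$ are totally ordered by divisibility. The numbers $-\log|b(i\kappa)|$ are therefore the sums of one convergent positive series over a nested family of index sets.

Such sums form a null set. Indeed, choose finitely many indices outside which the series has sum less than $\delta$. The family splits into finitely many consecutive parts, according to which of these indices are present. The corresponding sums lie in intervals of total length less than $\delta$. Thus $\Lambda_n(E_n)$ eventually lies in any neighborhood of a compact null set, and its measure tends to $0$.

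(3) By (2), $\norm{d_n}_{L^2(I_n)}\to0$. Let $\chi_n=\chi(\cdot-y_n)$, where $\chi$ is smooth, vanishes on $(-\infty,0]$ and equals $1$ on $[1,\infty)$; take $\chi_n=1$ if $y_n=-\infty$. By \eqref{prufer}, $\chi_n(q_n-\tilde q_n)\to0$ in $H^{-1}$. This sequence is equicontinuous in $H^s$, so it tends to $0$ in $H^s$.
\end{proof}

\section{Pure Multi-Solitons}\label{sec:multi}

We show here that the norming function of a pure multi-soliton can be prescribed freely.

\begin{proposition}\label{prop:multi}
Let $B\in\fS$ be a Blaschke product which is finite, or which divides $a_{q_0}$ for some $q_0\in H^s$. Let $\gamma$ be symmetric, holomorphic and nonvanishing near the zeros of $B$. There is a unique $q\in H^s$ with $a_q=B$ and norming function $\gamma$. It is the limit in $H^s$ of potentials obtained by keeping finitely many zeros.
\end{proposition}

We first prove a rigidity lemma, which will be used several times.

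\begin{lemma}\label{lem:rigid}
Let $\bM$ and $\tilde\bM$ be holomorphic $2\times2$ matrices on $\C_+$, with columns of length at most $1$, which tend to $\Id$ along the imaginary axis. Assume that $\det\bM=\det\tilde\bM=B$ is a Blaschke product and that $\bM\adj\tilde\bM\equiv0\bmod B$. Then $\bM=\tilde\bM$. The congruence holds in particular if the columns of both matrices satisfy $\mathbf m_-\equiv\lambda\mathbf m_+\bmod B$ with the same $\lambda$.
\end{lemma}

\begin{proof}
The function $G=\bM\tilde\bM^{-1}=\bM\adj\tilde\bM/B$ is holomorphic, and it is bounded by the Riesz factorization theorem. The boundary values of $\bM$ and $\tilde\bM$ are unitary, by the equality case in Hadamard's inequality. Hence $\norm G\leq1$. Since $\det G=1$, the matrix $G$ is unitary at every point. It is therefore constant, equal to $\Id$. The last claim follows from the identity $\bM(\adj\tilde\bM)p=\det(p,\tilde{\mathbf m}_+)\mathbf m_-+\det(\tilde{\mathbf m}_-,p)\mathbf m_+$.
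\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:multi}]
Uniqueness follows from Lemma~\ref{lem:rigid} and \eqref{norming}, since $M_q$ determines $q$ through \eqref{prufer}. For existence we use the following observation. Suppose that $v\in H^s$ and $\alpha_\pm\in\fS$ satisfy
\begin{equation}\label{noloss}
\alpha_-a_v\alpha_+=B,\qquad\alpha_-m_{-,v}(0,\cdot)\equiv\gamma\,\alpha_+m_{+,v}(0,\cdot)\mod B .
\end{equation}
Taking determinants with $m_{\pm,v}$ gives $\alpha_\mp a_v\equiv0\bmod B$. So the Blaschke products $\alpha_\pm$ have no zeros. Hence $\alpha_\pm=1$, and $v$ is the desired potential.

For finite $B$ we use the dressing method of Zakharov and Shabat~\cite{ZS}. Write $B=b_1\cdots b_N$ with $b_j=(z-z_j)/(z-\bar z_j)$, and let $g=(e^{-izx},-\gamma e^{izx})^T$. Define
\[
M_0=\Id,\qquad M_j=\big(\Id+(b_j-1)\Pi_j(x)\big)M_{j-1},
\]
where $\Pi_j(x)$ is the orthogonal projection onto the value at $z_j$ of $g_j=M_{j-1}g/(b_1\cdots b_{j-1})$. By induction, $g_j$ is holomorphic near the zeros of $B$. It does not vanish, since $\det(g_j,M_{j-1}e_2)=e^{-izx}$. The matrix $M=M_N$ is smooth in $x$, rational in $z$, contractive on $\C_+$ and unitary on $\R$. It satisfies $\det M=B$ and $Mg\equiv0\bmod B$, so it is symmetric by Lemma~\ref{lem:rigid}.

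Let $\Psi=Me^{-izx\sigma_3}$. Near the zeros of $B$, the product $\Psi\left(\begin{smallmatrix}1/B&0\\-\gamma/B&1\end{smallmatrix}\right)$ is holomorphic with determinant $1$. So the rational function $\Psi_x\Psi^{-1}$ has no pole in $\overline{\C_+}$. Being skew-Hermitian on $\R$, it has no finite pole at all. Expanding $M=\Id+\sum_{p\geq1}M^{(p)}z^{-p}$ at infinity, we find
\[
\Psi_x\Psi^{-1}=-iz\sigma_3+i[\sigma_3,M^{(1)}]=-iz\sigma_3+qJ,
\]
with $q$ real by symmetry. Thus $M$ solves \eqref{zs}. By \eqref{mono}, each $M(\cdot,z)$ lies in the algebra of bounded matrix functions with off-diagonal entries in $L^2$. So does each $M^{(p)}$, which is a finite linear combination of such values. The recursion $\partial_xM^{(p)}=-i[\sigma_3,M^{(p+1)}]+qJM^{(p)}$ shows that all derivatives of $M^{(1)}$ lie in this algebra. Hence $q$ belongs to every Sobolev space. By Lemma~\ref{lem:jost}, $M=M_q\diag(\alpha_-,\alpha_+)$, and \eqref{noloss} holds.

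For infinite $B$, exhaust the zeros by finite symmetric sets and let $q_n$ be the corresponding potentials. Then $a_{q_n}\to B$, and $q_n$ lies in the set $\cK$ associated with $\{q_0\}$. By Lemma~\ref{lem:weak}, any weak limit $v$ satisfies \eqref{noloss}, so it is the desired potential. Moreover $\sin\vt_{q_n}\to\sin\vt_v$ pointwise, and the $L^2$ norms converge by \eqref{mass}. Hence $\vt_{q_n}\to\vt_v$ in $L^2$, and $q_n\to v$ in $H^{-1}$ and thus in $H^s$.
\end{proof}

It is classical~\cite{Wa} that the $N$-soliton $U_{\mathbf c}(t;\mathbf x)$ corresponds to the simple eigenvalues $i\sqrt{c_j}/2$ and to norming constants $\Gamma_j(\mathbf c)e^{-x_j}$, where $\Gamma_j$ is real, continuous and nonvanishing.

\begin{remark}
The measure $\nu$ can have atoms. Let $q_n$ correspond to $B_n=\big(\frac{z-i/n}{z+i/n}\big)^n$ and $\gamma=1$. Then $\norm{q_n}_2^2=4$ and $M_{q_n}(0,\cdot)=\Id+(B_n-1)\Pi$, where $\Pi$ is the orthogonal projection onto $(1,-1)^T$. The columns have length at least $2^{-1/2}$, and $B_n\to e^{-2i/z}$. In \eqref{weak}, the factors $\alpha_\pm$ divide $e^{-2i/z}$ and are bounded below, so they equal $1$. Thus $a_v=e^{-2i/z}$ for some $v\in L^2$. Limits of this kind are known as rogue waves of infinite order~\cite{BLM}.
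\end{remark}

\section{Spectral Analysis at Infinity}\label{sec:infinity}

Let $q$ be a solution. We call \emph{ray of speed $c\in[-\infty,+\infty]$} a sequence $(t_n,x_n)$ such that $t_n\to+\infty$, $x_n/t_n\to c$, and $q(t_n,\cdot+x_n)$ converges weakly to a \emph{profile} $v$ and satisfies \eqref{weak}. Then $a=\alpha_-a_v\alpha_+$. By Proposition~\ref{prop:K}, every sequence with $t_n\to+\infty$ contains a ray. We write $\theta_n$ and $\cT_n$ for the values of $\theta$ and $\cT$ at $(t_n,x_n)$. For $c\in\R$, let $B^c\in\fS$ be the Blaschke product formed with the zeros of $a$ of speed $c$.

\begin{proposition}\label{prop:profile}
The following assertions hold.
\begin{enumerate}
\item If a ray of speed $c$ has a nonzero profile, then $c$ is the speed of an eigenvalue and $x_n-ct_n=O(\log t_n)$.
\item For each $c\in\R$ there is a factorization $a=a^{<c}B^ca^{>c}$ in $\fS$ such that every ray with $x_n-ct_n=o(\sqrt{t_n})$ satisfies
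\[
\alpha_-=a^{<c}b_-,\qquad\alpha_+=a^{>c}b_+,\qquad b_-a_vb_+=B^c,\qquad b_\pm\in\fS .
\]
The zeros and the boundary measure of $a^{<c}$ lie in $\{\fc\leq c\}$, and those of $a^{>c}$ lie in $\{\fc\geq c\}$.
\end{enumerate}
\end{proposition}

The proof rests on two lemmas. The first deals with the points whose speed differs from $c$, and the second with the real points of speed $c$.

\subsection{Sorting by speed}

\begin{lemma}\label{lem:sort}
Along a ray of speed $c$, the function $a_v\alpha_+$ has no zero and no boundary mass in $\{\fc<c\}$. The function $\alpha_-a_v$ has no zero and no boundary mass in $\{\fc>c\}$.
\end{lemma}

\begin{proof}
We prove the first claim; the second is obtained in the same way from $e^{-i\theta_n}\cT_n$. Let $z_0\in\overline{\C_+}$ with $\fc(z_0)<c$. Let $D$ be a small disc centered at $z_0$ with $\sup_D\fc<c$, and set $D^+=D\cap\C_+$. For large $n$ we have $|e^{i\theta_n}|\leq1$ on $D^+$, and $e^{i\theta_n}\to0$ there. By \eqref{key}, the entire functions $G_n=e^{i\theta_n}\cT_n$ satisfy
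\begin{equation}\label{Gn}
\norm{aG_n}\leq2,\qquad\norm{aG_n}\to|\alpha_-|\,|m_{-,v}(0,\cdot)|\,|m_+^0|\qquad\text{on }D^+ .
\end{equation}
If $z_0\in\C_+$, choose $\bar D\subset\C_+$ such that $a\neq0$ on $\partial D$. By the maximum principle, $G_n$ is uniformly bounded on $D$. Hence $|m_{-,v}(0,\cdot)|\,|m_+^0|\lesssim|a_v\alpha_+|$ on $D$, and $a_v\alpha_+$ does not vanish at $z_0$.

If $z_0\in\R$, let $H_n$ be the harmonic function on $D^+$ with boundary values $\log^+\norm{G_n}$. By \eqref{Gn} and the maximum principle,
\[
\log\norm{G_n}\leq H_n\leq\log(2/|a|)\qquad\text{on }D^+ .
\]
Thus $H_n$ is nonnegative, and it is uniformly bounded at any point where $a\neq0$. It vanishes on the diameter, because $G_n$ is unitary there. Odd reflection and Poisson's formula give $H_n\leq C\eta$ near $z_0$, uniformly in $n$. Passing to the limit, we obtain near $z_0$
\[
0\leq-\log|a_v\alpha_+|\leq C\eta-\log|m_{-,v}(0,\cdot)|-\log|m_+^0| .
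\]
By \eqref{nomass}, the boundary measure of $a_v\alpha_+$ vanishes near $z_0$.
\end{proof}

\subsection{Atoms of the boundary measure}
We use the following consequence of the theorem of Eremenko, Fuglede and Sodin~\cite{EFS} on the Riesz charge of a lower envelope. Here functions are identified when they agree almost everywhere.

\begin{theorem}[\cite{EFS}]\label{thm:EFS}
Let $D_1,D_2,D_3$ be subharmonic functions in a plane domain. If $\min(D_i,D_j)$ is subharmonic for all $i\neq j$, then $\min(D_1,D_2,D_3)$ is subharmonic.
\end{theorem}

\begin{lemma}\label{lem:atom}
Let $\xi_0\in\R$, $c=\fc(\xi_0)$ and $\omega=\nu_a(\{\xi_0\})$. For a ray of speed $c$, set $\omega_\pm=\nu_{\alpha_\pm}(\{\xi_0\})$. Then $\omega_-+\omega_+=\omega$. Moreover, the pair $(\omega_-,\omega_+)$ is the same for all rays with $x_n-ct_n=o(\sqrt{t_n})$.
\end{lemma}

\begin{proof}
Let $P(\zeta)=\im\zeta/|\zeta|^2$.

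\emph{Step 1: a scalar identity.} Let $m$ be one of the four functions $m_\pm^0$ and $m_{\pm,v}(0,\cdot)$. There is at most one direction $p\in\C^2$ for which $\det(p,m)$ vanishes identically or has an atom at $\xi_0$ in its boundary measure. Indeed, two such directions would give $|m(z)|\lesssim e^{-\delta P(z-\xi_0)}$ for some $\delta>0$, contradicting \eqref{nomass}. Fix a unit vector $p$ outside these directions, and set
\[
f_n=\det(p,m_+^0)\det\big(p,m_-(t_n,x_n,\cdot)\big),\qquad g_n=\det(m_-^0,p)\det\big(p,m_+(t_n,x_n,\cdot)\big).
\]
These functions are bounded by $1$. They converge to functions $f,g\not\equiv0$ with $\nu_f(\{\xi_0\})=\omega_-$ and $\nu_g(\{\xi_0\})=\omega_+$. By \eqref{key},
\begin{equation}\label{three}
e^{-i\theta_n}f_n+e^{i\theta_n}g_n=a\,\det(p,\cT_np).
\end{equation}

\emph{Step 2: rescaling.} Let $L_n=\max\big(|x_n-ct_n|^{1/2},|\xi_0t_n|^{1/3},t_n^{1/4}\big)$ and substitute $z=\xi_0+\zeta/L_n$. Along a subsequence,
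\[
\frac{\theta_n(z)-\theta_n(\xi_0)}{L_n}=\frac{x_n-ct_n}{L_n^2}\,\zeta+\frac{12\xi_0t_n}{L_n^3}\,\zeta^2+\frac{4t_n}{L_n^4}\,\zeta^3\longrightarrow\Theta(\zeta),
\]
where $\Theta$ is a nonconstant real polynomial. If $x_n-ct_n=o(\sqrt{t_n})$, then $\Theta$ does not depend on the ray: it is $12\sgn(\xi_0)\zeta^2$ if $\xi_0\neq0$, and $4\zeta^3$ if $\xi_0=0$.

Consider the means
\[
\cI(\phi,r)=\frac{2r}\pi\int_0^\pi\phi(re^{i\tau})\sin\tau\,d\tau .
\]
For $\phi=-\log|f(\xi_0+\cdot)|$, formula \eqref{rep} gives
\[
\cI(\phi,r)=\sum_j2\im z_j\min\Big(1,\frac{r^2}{|z_j-\xi_0|^2}\Big)+\int\min\Big(1,\frac{r^2}{|\tau-\xi_0|^2}\Big)d\nu_f(\tau)+\nu_\infty r^2 .
\]
This is nondecreasing in $r$ and tends to $\omega_-$ as $r\to0$. The same monotonicity holds for $\phi_n=-\log|f_n(\xi_0+\cdot)|$. Let $\varphi_n(\zeta)=-L_n^{-1}\log|f_n(z)|$. For fixed $R,r>0$ and large $n$, \eqref{L1} yields
\[
\cI(\varphi_n,R)=\cI(\phi_n,R/L_n)\leq\frac1r\int_r^{2r}\cI(\phi_n,r')\,dr'\longrightarrow\frac1r\int_r^{2r}\cI(\phi,r')\,dr' .
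\]
Hence $\limsup_n\cI(\varphi_n,R)\leq\omega_-$. We argue likewise for $\psi_n(\zeta)=-L_n^{-1}\log|g_n(z)|$.

Recall that a sequence of subharmonic functions which is locally bounded above either tends to $-\infty$ locally uniformly or has a subsequence converging in $L^1_{\mathrm{loc}}$ \cite[Theorem 4.1.9]{Ho}. So we may assume that $\varphi_n\to\varphi$ and $\psi_n\to\psi$ in $L^1_{\mathrm{loc}}(\C_+)$ and almost everywhere, where $\varphi,\psi\geq0$ are superharmonic. By Fatou's lemma,
\begin{equation}\label{means}
\cI(\varphi,R)\leq\omega_-,\qquad\cI(\psi,R)\leq\omega_+\qquad\text{for almost every }R .
\end{equation}

Now apply $L_n^{-1}\log|\cdot|$ to the three terms of \eqref{three}. After a further extraction, the limits are subharmonic functions
\[
X_1=\im\Theta-\varphi,\qquad X_2=-\im\Theta-\psi,\qquad X_3 .
\]
By \eqref{three} and the triangle inequality, $S=\max_iX_i$ is attained by at least two indices almost everywhere. In particular $S\leq|\im\Theta|$. The case $X_3\equiv-\infty$ does not occur: it would give $X_1=X_2$, hence $\varphi+\psi\geq2|\im\Theta|$, contradicting \eqref{means}.

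We also need a bound near $\zeta=0$. We have $|a(z)|\leq e^{-L_n\omega P(\zeta)}$ by \eqref{rep}, and $\cT_n$ is entire. So the product of \eqref{three} with $e^{iL_n\omega/\zeta}$ is bounded on the disc $\{P>1\}$ for each $n$. On the boundary of this disc, minus the origin, the left side of \eqref{three} shows that this product is at most $e^{CL_n}$. The maximum principle gives
\begin{equation}\label{X3}
X_3\leq C-\omega P\qquad\text{on }\{P>1\}.
\end{equation}

\emph{Step 3: comparison of two rays.} Take a second ray, possibly the same one, with the same $\Theta$. We mark its quantities with tildes. The functions
\[
D_i=\max(X_i+\tilde S,\ S+\tilde X_i),\qquad i=1,2,3,
\]
are subharmonic. For $i\neq j$ we have $\max(X_i,X_j)=S$ and $\max(\tilde X_i,\tilde X_j)=\tilde S$. Assuming for instance $X_j=S$, and distinguishing the cases $\tilde X_j=\tilde S$ and $\tilde X_i=\tilde S$, one checks that
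\[
\min(D_i,D_j)=\max(X_i+\tilde X_j,\ X_j+\tilde X_i).
\]
This is subharmonic, so $D=\min_iD_i$ is subharmonic by Theorem~\ref{thm:EFS}. On the one hand,
\[
D\leq\min(D_1,D_2)=-\min(\varphi+\tilde\psi,\ \psi+\tilde\varphi)\leq0 .
\]
On the other hand, $D\leq D_3\leq C-\omega P$ on $\{P>1\}$, by \eqref{X3}. Thus $D+\omega P$ is subharmonic and bounded above on $\C_+$, with upper limit at most $0$ on $\R\setminus\{0\}$. By the Phragm\'en-Lindel\"of principle, $D\leq-\omega P$.

Where $D=\min(D_1,D_2)$, this gives $\varphi+\tilde\psi\geq\omega P$. Elsewhere $D_3<S+\tilde S$, so that $X_3<S$ and $\tilde X_3<\tilde S$. There $X_1=X_2$ and $\tilde X_1=\tilde X_2$, that is, $\varphi-\psi=\tilde\varphi-\tilde\psi=2\im\Theta$. In both cases,
\[
\varphi+\tilde\psi\geq\min\big(\omega P,\ 2|\im\Theta|\big)\qquad\text{almost everywhere.}
\]
We apply $\cI(\cdot,R)$ and let $R\to\infty$. The right side tends to $\omega$ by dominated convergence, so \eqref{means} gives
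\[
\omega_-+\tilde\omega_+\geq\omega .
\]
Since $a=\alpha_-a_v\alpha_+$, we also have $\omega_-+\omega_+\leq\omega$. Taking the two rays equal proves the first claim. For two rays with $x_n-ct_n=o(\sqrt{t_n})$ we then get $\omega_-\geq\tilde\omega_-$, and equality follows by exchanging them.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:profile}]
By Lemma~\ref{lem:sort}, the zeros and the boundary measure of $a_v$ lie in $\{\fc=c\}$. This set contains at most two real points, and they carry no mass by Lemma~\ref{lem:atom}. So $a_v$ is a Blaschke product.

If $v\neq0$, then $a_v$ has a zero $z_0$, and $c=\fc(z_0)$. Let $k$ be the order of $z_0$ as a zero of $a$. The functions $\alpha_\pm$ vanish at $z_0$ to order less than $k$. Hence the derivatives of order less than $k$ of $m_-(t_n,x_n,\cdot)$ at $z_0$ do not all tend to $0$. By \eqref{norming}, they are $O(t_n^{k-1}|e^{2i\theta_n(z_0)}|)$. Therefore $2\im\theta_n(z_0)\leq(k-1)\log t_n+C$. Using $m_+$ instead, we get the same bound for $-2\im\theta_n(z_0)$. This proves (1).

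For (2), let $a^{<c}$ be the divisor of $a$ formed by the zeros and the boundary measure in $\{\fc<c\}$, together with the mass $\omega_-$ of Lemma~\ref{lem:atom} at each real point of speed $c$. Define $a^{>c}$ in the same way with $\{\fc>c\}$ and $\omega_+$. The claim follows from Lemmas~\ref{lem:sort} and~\ref{lem:atom}.
\end{proof}

\subsection{Comparison of two solutions}
Near the zeros of $B^c$, we define the \emph{asymptotic norming function} of $q$ by
\begin{equation}\label{gplus}
\gamma^+=\gamma\,\frac{a^{>c}}{a^{<c}} .
\end{equation}

\begin{proposition}\label{prop:compare}
Let $q,\tilde q$ be two solutions and let $(t_n,x_n)$ be a ray of speed $c$ for both. Assume that $c=\pm\infty$, or that $B^c=\tilde B^c$ and $\gamma^+\equiv\tilde\gamma^+\bmod B^c$. Then the profiles $v$ and $\tilde v$ are equal.
\end{proposition}

\begin{proof}
We may assume that one of the profiles is nonzero. By Proposition~\ref{prop:profile}, $c$ is then finite and $x_n-ct_n=O(\log t_n)$. Fix $x$, set
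\[
\bM_n=M(t_n,x_n+x,\cdot)\diag(1/a^{<c},1/a^{>c}),
\]
and define $\tilde\bM_n$ likewise. By \eqref{norming}, the columns of both matrices satisfy $\mathbf m_-\equiv\gamma^+e^{2i\theta}\mathbf m_+\bmod B^c$, with the same $\theta$. So $\bM_n\adj\tilde\bM_n\equiv0\bmod B^c$, and this congruence passes to the limit. By Proposition~\ref{prop:profile}, the limits are $M_v(x,\cdot)\diag(b_-,b_+)$ and $M_{\tilde v}(x,\cdot)\diag(\tilde b_-,\tilde b_+)$, both with determinant $B^c$. They coincide by Lemma~\ref{lem:rigid}. Hence $\vt_v=\vt_{\tilde v}$, and $v=\tilde v$.
\end{proof}

\section{Resolution and Stability of Multi-Solitons}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:res}]
Let $q=u/\sqrt2$, let $\nu=\nu_a$, and let $B$ be the Blaschke product of $a$. Write $B=B^{<c}B^cB^{>c}$ according to the speeds of the zeros. By Proposition~\ref{prop:multi}, there is a solution $\tilde q$ with $a_{\tilde q}=B$ and with norming function $\gamma^+B^{<c}/B^{>c}$ near the zeros of each $B^c$. Its asymptotic norming function is $\gamma^+$. Similarly, let $q_c$ be the solution with $a_{q_c}=B^c$ and norming function $\gamma^+$. Set $U^+=\sqrt2\,\tilde q$ and $U_c^+=\sqrt2\,q_c$. All these solutions stay in the set $\cK$ associated with $\{q(0)\}$.

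(i) Let $t_n\to+\infty$. By Proposition~\ref{prop:compare}, $(q-\tilde q)(t_n,\cdot+x_n)\rightharpoonup0$ for every sequence $x_n$. Lemma~\ref{lem:strong}(1), with $I_n=\R$, gives convergence in $H^s_\ul$. Real points have nonpositive speed, so by Lemma~\ref{lem:sort} the sequence $q(t_n)$ carries no radiation on $(\beta t_n-1,\infty)$. The sequence $\tilde q(t_n)$ carries none on $\R$, because $a_{\tilde q}$ is a Blaschke product. Lemma~\ref{lem:strong}(3) gives convergence in $H^s(\beta t,\infty)$.

(ii) Consider a sequence which is a ray of speed $c$ for all the solutions involved. The profile of $q$ equals that of $q_c$ if $c\in\mathcal C$, and it is zero otherwise. The profile of $q_{c'}$ is zero for $c'\neq c$. Since weak convergence in $\cK$ implies convergence in $H^s_{\mathrm{loc}}$, we obtain
\[
\limsup_{t\to+\infty}\norm[\Big]{q(t)-\sum_{c\in\mathcal C'}q_c(t)}_{H^s_\ul}\leq\sup_{c\in\mathcal C\setminus\mathcal C'}\ \sup_t\norm{q_c(t)}_{H^s}.
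\]
Now $\sum_cF_{q_c}(h)\leq F_q(h)<\infty$. By \eqref{mass} and equicontinuity, the right side tends to $0$ as $\mathcal C'$ increases to $\mathcal C$.

(iii) Assume first that $c\notin\mathcal C$. Every ray with $x_n=ct_n$ then has $v=0$, and its left factors for $q$ and $\tilde q$ are $a^{<c}$ and $B^{<c}$. Write $\vt=\vt_{q(t)}$ and $\tilde\vt=\vt_{\tilde q(t)}$. By \eqref{mass} and \eqref{rep},
\[
\lim_{t\to+\infty}\frac1{h^2}\int_{-\infty}^{ct}\big(\sin^2\vt-\sin^2\tilde\vt\big)\,dx=2\int_{\{\fc<c\}}\frac{d\nu(\xi)}{1+4h^2\xi^2}.
\]
The integrand on the left differs from $(\sin\vt-\sin\tilde\vt)^2$ by at most $2|\tilde\vt|\,|\vt-\tilde\vt|$. The integral of this error tends to $0$, by Lemma~\ref{lem:strong}(2) applied to $\tilde q$ on $\R$. As $h\to0$, Lemma~\ref{lem:prufer} and equicontinuity show that $h^{-1}\sin\vt\to q$ and $h^{-1}\sin\tilde\vt\to\tilde q$ in $L^2$, uniformly in $t$. Therefore $\int_{-\infty}^{ct}|q-\tilde q|^2\to2\nu(\{\fc<c\})$, which is the claim. Since $\mathcal C$ is countable, the remaining values of $c$ follow by monotonicity in $c$.
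\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
Let $q_*=U_{\mathbf c}(0;\mathbf x)/\sqrt2$. Then $B_*=a_{q_*}$ is the Blaschke product with zeros $z_j=i\sqrt{c_j}/2$; let $\gamma_j$ be the norming constants. It suffices to show that, if $q_n$ are solutions with $q_n(0)\to q_*$ in $H^s$, then the conclusion holds for large $n$. Let $\cK$ be associated with the compact set $\{q_n(0):n\geq1\}\cup\{q_*\}$.

We have $a_n:=a_{q_n}\to B_*$, and the zeros of $a_n$ of speed at least $\beta$ lie in a fixed compact subset of $\C_+$. By Hurwitz's theorem, for large $n$ there are exactly $N$ of them. They are simple, they satisfy $z_{n,j}\to z_j$, and they are purely imaginary by symmetry. Their norming constants $\gamma_{n,j}$ are real and converge to $\gamma_j$. Write $a_n=B_ng_n$, where $B_n$ is the Blaschke product with these $N$ zeros, so that $g_n\to1$. Let $V_n$ be the solution with
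\[
a_{V_n}=B_n\qquad\text{and norming constants}\qquad\gamma_{n,j}/g_n(z_{n,j}).
\]
For large $n$, $\sqrt2\,V_n$ is an $N$-soliton whose speeds and phases tend to $\mathbf c$ and $\mathbf x$. Moreover $V_n(t)\in\cK$.

Fix a large $n$. For $c\geq\beta$ we have $a_n^{<c}=g_nB_n^{<c}$ and $a_n^{>c}=B_n^{>c}$. By \eqref{gplus}, $q_n$ and $V_n$ have the same asymptotic norming constants at the points $z_{n,j}$. By Proposition~\ref{prop:compare}, they have the same profile along every ray of speed at least $\beta$. As in the proof of Theorem~\ref{thm:res}(i), Lemma~\ref{lem:strong}(3) gives \eqref{asy} as $t\to+\infty$.

To prove \eqref{orb}, let $(t_n,x_n)$ be arbitrary. By \eqref{norming}, the columns of
\[
\bM_n=M_{q_n(t_n)}(x_n+x,\cdot)\diag(1/g_n,1)\qquad\text{and}\qquad\tilde\bM_n=M_{V_n(t_n)}(x_n+x,\cdot)
\]
satisfy the same linear relation at each $z_{n,j}$. So $\bM_n\adj\tilde\bM_n$ vanishes at these points. Along any subsequence given by Lemma~\ref{lem:weak}, the two limits have determinant $B_*$, and they coincide by Lemma~\ref{lem:rigid}. Hence $(q_n-V_n)(t_n,\cdot+x_n)\rightharpoonup0$. Neither sequence carries radiation on $\R$, since every divisor of $B_*$ is a Blaschke product. By Lemma~\ref{lem:strong}(3), $\norm{q_n(t_n)-V_n(t_n)}_{H^s}\to0$. As $t_n$ is arbitrary, this proves \eqref{orb} for $\mathbf x^+$.

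Finally, we apply the same argument to $q_n(-t,-x)$, which has the same eigenvalues and the reciprocal norming constants. This gives both statements for $\mathbf x^-$, with the same speeds and with norming constants $\gamma_{n,j}\,g_n(z_{n,j})$.
\end{proof}

\begin{remark}
The theorem of Le Coz and Wang~\cite{LW} measures the distance to the $N$-solitons with the original speeds $\mathbf c$. This form also follows. For $V_n(t_n)$, relation \eqref{norming} at $z_{n,j}$ has the coefficient $\pm e^{-\sqrt{c_{n,j}}(x-y_{n,j})}$, where $c_{n,j}=\fc(z_{n,j})$ and $y_{n,j}\in\R$. Let $W_n$ be the potential with $a_{W_n}=B_*$ and coefficients $\pm e^{-\sqrt{c_j}(x-y_{n,j})}$. Along any sequence of translations, the two coefficients have the same limits in $\R\cup\{\infty\}$. The limit matrices then have a common null vector at each $z_j$, and the argument above gives $\norm{V_n(t_n)-W_n}_{H^s}\to0$.
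\end{remark}

\begin{thebibliography}{99}

\bibitem{AM} M.~A. Alejo and C.~Mu\~noz, Nonlinear stability of mKdV breathers, \emph{Comm. Math. Phys.} 324 (2013).

\bibitem{BKV} R.~Badreddine, R.~Killip and M.~Visan, Asymptotic stability of Benjamin--Ono multisolitons in $L^2(\R)$, arXiv:2606.12951.

\bibitem{BLM} D.~Bilman, L.~Ling and P.~D. Miller, Extreme superposition: rogue waves of infinite order and the Painlev\'e-III hierarchy, \emph{Duke Math. J.} 169 (2020).

\bibitem{CL} G.~Chen and J.~Liu, Soliton resolution for the focusing modified KdV equation, \emph{Ann. Inst. H. Poincar\'e C} 38 (2021); arXiv:1907.07115.

\bibitem{Ch} X.~Chen, Failure of fixed-profile modified scattering and generalized modified scattering for the 1D defocusing cubic NLS, arXiv:2608.02534.

\bibitem{Ec} J.~Eckhardt, Long-time asymptotics for the Korteweg--de Vries equation with integrable reflectionless initial data, arXiv:2311.01878.

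\bibitem{EFS} A.~Eremenko, B.~Fuglede and M.~Sodin, On the Riesz charge of the lower envelope of $\delta$-subharmonic functions, \emph{Potential Anal.} 1 (1992), 191--204.

\bibitem{ES} A.~Eremenko and M.~Sodin, The value distribution of meromorphic functions and meromorphic curves from the point of view of potential theory, \emph{St. Petersburg Math. J.} 3 (1992).

\bibitem{Ga} J.~B. Garnett, \emph{Bounded Analytic Functions}, Academic Press, 1981.

\bibitem{GGM} L.~Gassot, P.~G\'erard and P.~D. Miller, A proof of the soliton resolution conjecture for the Benjamin--Ono equation, arXiv:2601.10488.

\bibitem{GPR} P.~Germain, F.~Pusateri and F.~Rousset, Asymptotic stability of solitons for mKdV, \emph{Adv. Math.} 299 (2016).

\bibitem{HKV} B.~Harrop-Griffiths, R.~Killip and M.~Visan, Sharp well-posedness for the cubic NLS and mKdV in $H^s(\R)$, \emph{Forum Math. Pi} 12 (2024); arXiv:2003.05011.

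\bibitem{Ho} L.~H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, Springer, 1983.

\bibitem{KV} R.~Killip and M.~Visan, Orbital stability of KdV multisolitons in $H^{-1}$, \emph{Comm. Math. Phys.} 389 (2022).

\bibitem{KVZ} R.~Killip, M.~Visan and X.~Zhang, Low regularity conservation laws for integrable PDE, \emph{Geom. Funct. Anal.} 28 (2018).

\bibitem{KT18} H.~Koch and D.~Tataru, Conserved energies for the cubic nonlinear Schr\"odinger equation in one dimension, \emph{Duke Math. J.} 167 (2018).

\bibitem{KT24} H.~Koch and D.~Tataru, Multisolitons for the cubic NLS in 1-d and their stability, \emph{Publ. Math. IH\'ES} 140 (2024); arXiv:2008.13352.

\bibitem{Ko} S.~Kotani, On limit set of KdV flow: an extension of Remling theorem, arXiv:1304.6785.

\bibitem{LW} S.~Le Coz and Z.~Wang, Stability of the multi-solitons of the modified Korteweg--de Vries equation, \emph{Nonlinearity} 34 (2021); arXiv:2010.00814.

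\bibitem{MS} J.~H. Maddocks and R.~L. Sachs, On the stability of KdV multi-solitons, \emph{Comm. Pure Appl. Math.} 46 (1993).

\bibitem{MM} Y.~Martel and F.~Merle, Refined asymptotics around solitons for gKdV equations, \emph{Discrete Contin. Dyn. Syst.} 20 (2008); arXiv:0706.1178.

\bibitem{MMT} Y.~Martel, F.~Merle and T.-P. Tsai, Stability and asymptotic stability in the energy space of the sum of $N$ solitons for subcritical gKdV equations, \emph{Comm. Math. Phys.} 231 (2002), 347--373.

\bibitem{Re} C.~Remling, The absolutely continuous spectrum of Jacobi matrices, \emph{Ann. of Math.} 174 (2011).

\bibitem{Wa} M.~Wadati, The modified Korteweg--de Vries equation, \emph{J. Phys. Soc. Japan} 34 (1973).

\bibitem{ZS} V.~E. Zakharov and A.~B. Shabat, Integration of nonlinear equations of mathematical physics by the method of inverse scattering. II, \emph{Funct. Anal. Appl.} 13 (1979).

\end{thebibliography}

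\end{document}
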